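# Critical energy and Chern numbers of electrons in a weak random magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** A lattice electron in two dimensions is studied in a random magnetic field of strength $h$ and a random potential of comparable strength $w$. For small $h$, the energy separating localized states from states with nonzero Hall conductance is shown to be
$$E_c=4-\frac{\pi^2h^2-w^2}{6\pi}\,\ln\frac1h ,$$
up to an error $h^2(\ln\frac1h)^\eta$ for any $\eta>0$. Beyond $\pm E_c$ we prove Anderson localization in the infinite system. Just inside $\pm E_c$ we prove that the fraction of states with nonzero Chern number tends to one. The second statement concerns samples that grow as the disorder weakens, and does not imply a metallic phase at fixed disorder.

---

Scaling theory [1] holds that any amount of potential disorder localizes an electron in two dimensions. A proof of pure point spectrum for the planar Anderson model has recently been announced [2]. That argument works with real symmetric matrices, so it does not cover magnetic fields.

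For a random field of zero mean, Sheng and Weng [3] counted the eigenstates with nonzero Hall conductance on lattices of up to $12\times12$ sites. They found energies $\pm E_c$ outside which the proportion of such states falls with the sample size. Inside, it rises towards an extrapolated value $0.68$, which they read as a metallic phase. Field theory [4] and later numerical work [5] favour localization on very long scales instead.

The rigorous results known to us concern the extreme tails of the spectrum. Localization near the spectral edges was proved for specially correlated fluxes [6], and for fluxes that stay away from $0$ and $\pi$ [7]. With a random potential, general methods apply outside the clean band $[-4,4]$ [8]. For the three-dimensional Anderson model without a field, Elgart [9] pushed localization to the scale of the second-order shift of the band edge.

The Hall conductance of an eigenstate is a Chern number, and has long served as a test for extended states [10]. In a Landau band a sum rule forces some of these integers to be nonzero. At zero mean field there is no such rule. Their fluctuations have been studied in random matrix models [11], but we know of no earlier proof that the random flux model has many nonzero ones.

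In this Letter both branches of the picture in Ref. [3] are derived at weak disorder. We obtain $E_c$ in closed form and prove localization all the way to it. On its inner side we show that the saturation value in this limit is $1$. The main new observation is that a Chern number is a cubic polynomial in the signs of suitable Fourier modes of the disorder.

The Hamiltonian is that of Ref. [3],
$$H=-\sum_{\langle xy\rangle}e^{ia_{xy}}c_x^\dagger c_y+\sum_xV_xc_x^\dagger c_x .\tag{1}$$
The plaquette fluxes $\phi_p$ are uniform on $[-\pi h,\pi h]$, the $V_x$ are uniform on $[-w,w]$, and all are independent. We fix $\kappa>0$, take $w=\kappa h$, and put
$$\sigma^2=\frac{\pi^2h^2}3,\qquad v^2=\frac{w^2}3,\qquad \Lambda=\ln\frac1h,\qquad E_c=4-\frac{\sigma^2-v^2}{2\pi}\Lambda .\tag{2}$$
Constants may depend on $\kappa$.

On an $L\times L$ torus the total flux is made zero by subtracting the mean $\bar\phi$ from every $\phi_p$. We use the Coulomb gauge. Thus $-\Delta f=\phi-\bar\phi$ on the dual lattice, with $f$ of mean zero, and a link $e$ carries the phase $A_e=f_{\rm left}-f_{\rm right}$.

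The twisted Hamiltonian $H(\theta)$ has an extra phase $2\pi\theta_\mu/L$ on links in direction $\mu$. Shifting $\theta$ by $m\in\mathbb Z^2$ conjugates it by $e^{2\pi im\cdot x/L}$. If its $n$-th eigenvalue $E_n(\theta)$ is simple for all $\theta$, the eigenvectors form a line bundle over $\mathbb R^2/\mathbb Z^2$. The Chern number $C_n$ of this bundle is the Hall conductance in units of $e^2/h$. Otherwise we set $C_n=0$.

**Theorem 1.** *Let $0<\eta<1$ and $I=\{E:|E|\ge E_c+h^2\Lambda^\eta\}$. For all sufficiently small $h$:*

*(a) On $\mathbb Z^2$,*
$$\mathbb E\sup_t|\langle\delta_x,e^{-itH}1_I(H)\delta_y\rangle|\le C_h\,e^{-h|x-y|/\Lambda^2}.$$
*The spectrum in $I$ is almost surely pure point, with exponentially decaying eigenfunctions.*

*(b) On a large torus, with probability at least $1-e^{-c_hL}$, every band $E_n(\cdot)$ that meets $I$ has $C_n=0$.*

**Theorem 2.** *Fix $0<a<1$ and $N\ge1$. Let $h\to0$ with*
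$$h^{-1/2}\le L\le h^{-1}\Lambda^{-a}.\tag{3}$$
*Let $\lambda_n(\theta)$ be the $n$-th smallest of the numbers $|k+\theta|^2$, $k\in\mathbb Z^2$.*

*(a) In probability, uniformly in $\theta$ and $n\le N$,*
$$(L/2\pi)^2\,(E_n(\theta)+E_c)\to\lambda_n(\theta).$$

*(b) With $C$ depending only on $\kappa$,*
$$\limsup_{h\to0}\ \frac1N\,\mathbb E\,\#\{n\le N:|C_n|\le n^{1/5}\}\le CN^{-1/12}.$$

The substitution $c_x\to(-1)^{x_1+x_2}c_x$, $V\to-V$ reverses the sign of $H$, at most shifting $\theta$. So the upper edge behaves in the same way, and we treat only the lower one.

To compare with Ref. [3], take a width $\Delta E$ between $h^2\Lambda^\eta$ and $h$, and $L=\lceil K/\sqrt{\Delta E}\,\rceil$ with $K$ large. As $h\to0$, the spectrum starts at $-E_c+o(\Delta E)$, and about $K^2/4\pi$ bands lie below $-E_c+\Delta E$. The expected fraction of them with $C_n\ne0$ is at least $1-CK^{-1/6}$. The two theorems therefore locate the onset of these states to within $h^2\Lambda^\eta$.

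Both proofs rest on an estimate that isolates the logarithm in (2). This logarithm is the counterterm known from continuum operators with white-noise potential or field [12]. The exponential substitution used below is that of Ref. [13].

Assume (3) and put $\varepsilon=hL$. Write $X\prec y$ if, for all $\delta,p>0$ and small $h$, we have $\mathbb P(X>\Lambda^\delta y)\le\Lambda^{-p}$. Let $e_k=L^{-1}e^{2\pi ik\cdot x/L}$. Superscripts $<$ and $>$ denote the parts of a field with $|k|\le M$ and $|k|>M$, where $M=\Lambda^4$. Let $\chi$ be the mean-zero solution of $\Delta\chi=V^>$.

Call a link field $\tau$ *admissible* if $|\tau_e|\le10/L$ and its plaquette fluxes are at most $10/L^2$ in modulus. Let $H_\tau$ have link phases $A+\tau$. For $e=(x,y)$ define
$$(\nabla_\tau u)_e=e^{i\tau_e}u_y-u_x,\qquad j_e(u)={\rm Im}(\bar u_xe^{i\tau_e}u_y),$$
$$b_\tau(u)=2\sum_eA^<_ej_e(u)+\sum_xV^<_x|u_x|^2,\qquad \|u\|_*^2=\|\nabla_\tau u\|^2+L^{-2}\|u\|^2 .$$
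The norms $\|\cdot\|_*$ for different admissible $\tau$ are uniformly equivalent.

**Lemma.** *There are random variables $X\prec\varepsilon$ and $Y\prec\varepsilon\Lambda^{-a}$ such that $\|\chi\|_\infty\le Y$ and, for all admissible $\tau$ and all $\psi=e^\chi u$,*
$$|b_\tau(u)|\le X\|u\|_*^2,\qquad \big|\langle\psi,(H_\tau+E_c)\psi\rangle-\|\nabla_\tau u\|^2-b_\tau(u)\big|\le Y\|u\|_*^2 .\tag{4}$$

*Proof.* Consider a trigonometric polynomial of degree at most $m$ whose values are linear in the disorder and have standard deviation at most $s$. Its supremum is comparable to its maximum over a grid of $O(m^2)$ points. By Hoeffding's inequality this supremum has $L^p$ norm at most $C_ps\sqrt{\ln2m}$.

The eigenvalues of $-\Delta$ are $\omega_k\asymp|k|^2/L^2$. Summing over dyadic shells in the case of $f^>$ and $\chi$, we obtain
$$\begin{gathered}
\|f^>\|_\infty,\ \|\chi\|_\infty\prec\varepsilon/M,\qquad \|A\|_\infty,\ \|\nabla\chi\|_\infty\prec h\Lambda^{3/2},\\
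\|A^<\|_\infty,\ \|\nabla\Delta^{-1}(V^<-\bar V)\|_\infty\prec h,\qquad \|V^<\|_\infty\prec hM/L,\qquad|\bar V|,\ |\bar\phi|\prec h/L .
\end{gathered}\tag{5}$$
The bound on $b_\tau$ follows from $|j_e(u)|\le|u_x||(\nabla_\tau u)_e|$ and a summation by parts in the potential term.

For the second bound, start from
$$|e^{iA}z'-z|^2=\cos A\,|z'-z|^2+(1-\cos A)(|z|^2+|z'|^2)+2\sin A\,{\rm Im}(\bar zz').$$
With $S_x=\frac12\sum_{e\ni x}A_e^2$, this gives
$$\langle\psi,(H_\tau+4)\psi\rangle=\|\nabla_\tau\psi\|^2+2\sum_eA_ej_e(\psi)+\sum_x(S_x+V_x)|\psi_x|^2\tag{6}$$
up to $O(\|A\|_\infty^2\|\nabla_\tau\psi\|^2+\|A\|_\infty^3\|\psi\|^2)$. By (5), $\|\psi\|_*^2/\|u\|_*^2\prec\Lambda^3$ uniformly in $u$. So this error is within the allowance in (4).

*High modes of the field.* Summation by parts gives
$$\sum_eA_e^>j_e=\sum_pf_p^>\sum_{e\in\partial p}j_e .$$
For four complex numbers in cyclic order,
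$$\sum_i{\rm Im}(\bar z_iz_{i+1})={\rm Im}[(\bar z_3-\bar z_1)(z_4-z_2)].$$
Gauge $\tau$ onto one link of $p$. The identity then bounds the circulation of $j(\psi)$ around $p$ by $C\sum_{\partial p}|\nabla_\tau\psi|^2+CL^{-2}\sum_{x\in p}|\psi_x|^2$. Hence $A^>$ contributes at most $C\|f^>\|_\infty\|\psi\|_*^2$ to the linear term of (6). Relative to $\|u\|_*^2$ this is $\prec\varepsilon/\Lambda$.

*High modes of the potential.* For $g=e^\chi$ we have exactly
$$\|\nabla_\tau\psi\|^2=\sum_eg_xg_y|(\nabla_\tau u)_e|^2-\sum_x\frac{(\Delta g)_x}{g_x}|\psi_x|^2 .$$
Here $\Delta g/g=V^>+\Gamma+O(\|\nabla\chi\|_\infty^3)$, with $\Gamma_x=\frac12\sum_{y\sim x}(\chi_y-\chi_x)^2$. This cancels $V^>$ in (6). Replacing $g$ by $1$ in the remaining terms has relative cost $\prec(\varepsilon/M)(1+\varepsilon^2\Lambda^3+\varepsilon M)$, which is allowed.

*The quadratic terms.* What remains is $\langle u,Uu\rangle$, where $U=S-\Gamma-(4-E_c)$. Its mean is determined by
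$$\mathbb ES_x=\frac{\sigma^2}{L^2}\sum_{k\ne0}\frac1{\omega_k}=\frac{\sigma^2}{2\pi}\ln L+O(h^2),\qquad \mathbb E\Gamma_x=\frac{v^2}{2\pi}\ln\frac LM+O(h^2).$$
By the choice (2), $L^2|\mathbb EU_x|\le C\varepsilon^2\ln(M/\varepsilon)\prec\varepsilon\Lambda^{-a}$.

Let $\langle k\rangle=1+{\rm dist}(k,L\mathbb Z^2)$ and $\hat U_q=\langle e_{k+q},(U-\mathbb EU)e_k\rangle$. This is a centred quadratic form in the disorder. Its matrix has squared Hilbert–Schmidt norm at most
$$C\sum_k\langle k\rangle^{-2}\langle q-k\rangle^{-2}\le C\langle q\rangle^{-3/2}.$$
The Hanson–Wright inequality gives $\|\hat U_q\|_{L^p}\le C_ph^2\langle q\rangle^{-3/4}$. The same convolution bound shows that the matrix $\langle k\rangle^{-1}\hat U_{k-k'}\langle k'\rangle^{-1}$ has squared Hilbert–Schmidt norm at most $C\sum_q|\hat U_q|^2\langle q\rangle^{-3/2}\prec h^4$. So $U-\mathbb EU$ has relative size $\prec\varepsilon^2$. ∎

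We first consider the band tail. Write $G_D=(H_D-E)^{-1}$ for the restriction to a finite set $D$, with $E$ real. The following facts hold for arbitrary fixed fluxes.

- **(F1)** Averaging over $V_x,V_y$ alone gives $\mathbb E|G_D(x,y)|^{1/2}\le Cw^{-1/2}$ [14].
- **(F2)** An interval $J$ contains an eigenvalue with probability at most $C|J||D|/w$, and two eigenvalues with probability at most $C(|J||D|/w)^2$ [15]. In particular $\mathbb E\|G_D\|^{1/2}\le C(|D|/w)^{1/2}$.
- **(F3)** For $0<s<1$ the normalized eigenfunctions satisfy
$$\mathbb E\sum_{E_j\in J}|\psi_j(x)\psi_j(y)|\le C_{w,s}\Big(\int_J\mathbb E|G_D(x,y)|^s\,dE\Big)^{1/(2-s)} .$$
An exponential bound on the left side, uniform in $D$, gives dynamical localization at the same rate. It also gives pure point spectrum with exponentially decaying eigenfunctions [8,16].

*Proof of Theorem 1.* Put $J=[-5,-E_c-\frac12h^2\Lambda^\eta]$ and $a=\eta/3$. Let $\ell$ be the largest even integer below $\frac12h^{-1}\Lambda^{-a}$. Distances are taken in the maximum norm. For use in part (b), we allow a constant $\beta$ with $|\beta|\le\ell^{-2}$ to be added to all fluxes.

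*Good squares.* Call a square of side $\ell$ good if $H+E_c\ge-\ell^{-2}$ on functions supported in it. Enclose it in a square of side $2\ell$, and close that into a torus. Choose $\tau$ with flux $\bar\phi+\beta$ on $\ell$ columns containing the small square, and the opposite flux on the other columns. On the small square, $H$ is gauge equivalent to $H_\tau$.

By (5), $\tau$ can be taken admissible outside an event of probability $O(\Lambda^{-p})$. The Lemma then shows that a square fails to be good with probability $O(\Lambda^{-p})$, for every $p$.

Take a partition of unity $\sum_ig_i^2=1$, subordinate to squares of side $\ell$ on a grid of mesh $\ell/2$, with $|\nabla g_i|\le C/\ell$. Then $\|H-\sum_ig_iHg_i\|\le C\ell^{-2}$. Suppose all squares meeting $D$ are good. Since $\ell^{-2}\ll h^2\Lambda^\eta$, we get $H_D-E\ge\ell^{-2}$ for $E\in J$. Conjugation by $e^{\pm x_\mu/2\ell}$ changes the real part of $H_D$ by at most $\ell^{-2}/2$. Therefore
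$$|G_D(x,y)|\le2\ell^2e^{-|x-y|/2\ell}.\tag{7}$$

*One large box.* Let $r=\lceil4\Lambda^3\ell\rceil$. The box $B_r(x)$ contains $\lfloor\Lambda\rfloor$ concentric square annuli of width $\Lambda^2\ell$, more than $2\ell$ apart. Each meets $O(\Lambda^5)$ squares, and different annuli depend on disjoint variables. So some annulus $\mathcal A$ meets only good squares, except with probability $\Lambda^{-\lfloor\Lambda\rfloor}$. This is smaller than any power of $h$.

On that event let $D\subset B_r(x)$, $|y-x|=r$ and $\psi=G_D\delta_y$. Applying (7) to $\mathcal A\cap D$ gives $|\psi|\le h^{-C}e^{-c\Lambda^2}\|G_D\|$ next to the middle line of $\mathcal A$. If $P$ projects onto the region inside that line, then $P\psi=G_D[H_D,P]\psi$. Hence
$$|G_D(x,y)|\le h^{-C}e^{-c\Lambda^2}\|G_D\|^2 .$$
Let $\mathbb E_V$ average over the potential only, and define
$$Q_x=\max_{D\subset B_r(x),\ |y-x|=r}\mathbb E_V|G_D(x,y)|^{1/4}.$$
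This depends only on the fluxes in $B_r(x)$. Use (F2) on the good event, and (F1) with the Cauchy–Schwarz inequality off it. For every $p$,
$$Q_x\le Cw^{-1/4},\qquad\mathbb EQ_x=O(h^p).\tag{8}$$

*Iteration.* We follow the finite-volume method of Ref. [14], at fixed fluxes. Let $D$ be any finite set and $|y-x|\ge r+2$. Two resolvent identities write $G_D(x,y)$ as a sum of terms
$$G_{D\cap B_r(x)}(x,z)\ G_D(z',z'')\ G_{D\setminus B_{r+1}(x)}(x',y),$$
each multiplied by a phase. Here $z'\sim z$ and $z''\sim x'$ are at distance $r+1$ from $x$. The outer factors are independent of each other and of $V_{z'},V_{z''}$. By (F1),
$$\mathbb E_V|G_D(x,y)|^{1/4}\le h^{-C}Q_x\sum_{|x'-x|=r+2}\mathbb E_V|G_{D\setminus B_{r+1}(x)}(x',y)|^{1/4}.$$

Iterate $n=\lfloor|x-y|/(r+2)\rfloor$ times. This produces at most $(Cr)^n$ sequences of centres. In each sequence the centres are more than $r+1$ apart, so at least $n/16$ of the boxes $B_r$ are disjoint. Average over the fluxes and use (8) with $p$ large:
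$$\mathbb E|G_D(x,y)|^{1/4}\le Cw^{-1/4}h^n .\tag{9}$$
The decay rate is $\Lambda/(r+2)\ge ch\Lambda^{a-2}$. Now (F3) and Jensen's inequality give part (a).

*Chern numbers.* Fix $h$, so that constants may now depend on it. Let $B$ be a box of radius $\lfloor L/10\rfloor$ in the torus, centred at $x$. Given the $\phi_p$ in $B$, the mean $\bar\phi$ has density at most $L^2/2\pi h$. Also $|\bar\phi|\le\ell^{-2}$ except with probability $2e^{-cL^2}$. Integrating (9) over $\beta$, and using (F1) on the exceptional event, gives
$$\mathbb E|G_B(x,z)|^{1/4}\le e^{-cL},\qquad z\in\partial B.\tag{10}$$
These moduli do not depend on $\theta$. We draw two consequences.

First, suppose $E$ is an eigenvalue of $H(\theta)$ for some $\theta$. Centring $B$ at the maximum of the eigenfunction gives $2\sum_z|G_B(x,z)|\ge1$. For fixed $E\in J$ this has probability at most $e^{-2c_1L}$, for some $c_1>0$.

Second, the torus resolvent obeys $|G(x,y)|\le2\|G\|\sum_z|G_B(x,z)|$ for $y\notin B$. Combine (10), (F2) and (F3) with $s=1/8$, decreasing $c_1$ if necessary. Outside an exponentially unlikely event, each eigenvector of $H(0)$ with energy in $J$ is within $e^{-2c_1L}$ of its restriction $\psi'$ to such a box.

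Place a grid of mesh $\delta=e^{-c_1L}$ in $J$. Outside an exponentially unlikely event, no band meets a grid point. By (F2) we may also assume that the eigenvalues of $H(0)$ in $J$ are $10\delta$ apart. A band that reaches below $-E_c-h^2\Lambda^\eta$ then stays in one grid interval, at distance at least $\delta$ from all other bands.

Using coordinates on the box, form the vectors $e^{-2\pi i\theta\cdot x/L}\psi'(x)$. They transform correctly under $\theta\to\theta+m$, and $H(\theta)-E_n(0)$ maps them to vectors of norm $O(\delta^2)$. Their projections onto the $n$-th eigenspace therefore form a nowhere vanishing section. Hence $C_n=0$. ∎

We now turn to the inner side of $E_c$. The idea of reading band topology from phases around loops in reciprocal space appears in Ref. [17]. Here the loops are lattice triangles and their phases are random.

*Proof of Theorem 2.*

*Step 1: an effective Hamiltonian.* For $\theta\in[0,1]^2$, let $\mathcal K(\theta)$ be the operator with quadratic form
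$$(L/2\pi)^2\langle e^\chi u,(H(\theta)+E_c)e^\chi u\rangle .$$
By the Lemma, $\mathcal K=\mathcal D+\mathcal B+\mathcal B'$, where $\mathcal B$ comes from $b_\tau$ and
$$\pm\mathcal B\le CX(1+\mathcal D),\qquad\pm\mathcal B'\le CY(1+\mathcal D).$$
The kinetic part $\mathcal D$ is diagonal in the $e_k$, with entries $|k+\theta|^2+O(L^{-2})$ at fixed $k$. By (3), $X^2+Y+L^{-2}=o(\varepsilon)$ in probability.

For fixed $k,k'$ and $q=k-k'$, inserting the Coulomb gauge in $b_\tau$ gives $\mathcal B_{kk'}=\varepsilon W_{kk'}(\theta)+o(\varepsilon)$, where
$$W_{kk'}(\theta)=\zeta_q-i\,t\,\zeta_q',\qquad t=\frac{q\times(k+k'+2\theta)}{|q|^2}.\tag{11}$$
Here $t=0$ for $q=0$, and $\zeta_q=\langle e_q,V\rangle/4\pi^2h$, $\zeta'_q=\langle e_q,\phi\rangle/4\pi^2h$.

Only finitely many $q$ will matter. By the central limit theorem and a coupling, we may replace $Z_q=(\zeta_q,\zeta_q')$ by its Gaussian limit at a cost $o(\varepsilon)$. For $q\ne0$ the limits are independent circular complex Gaussians, subject only to $Z_{-q}=\bar Z_q$. Their variances are positive and depend only on $\kappa$.

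Take a continuous compactly supported cutoff $\rho$ that equals one on a disc, large in terms of $N$. On $\ell^2(\mathbb Z^2)$ define
$$\mathcal M_\varepsilon(\theta)_{kk'}=|k+\theta|^2\delta_{kk'}+\varepsilon\rho(k+\theta)\rho(k'+\theta)W_{kk'}(\theta).$$
It has the same covariance under $\theta\to\theta+m$ as $H(\theta)$.

In both $\mathcal K$ and $\mathcal M_\varepsilon$, eliminate by a Schur complement the modes with $|k+\theta|^2>\lambda_{N+1}(\theta)+1$. At energies below $\lambda_{N+1}+\frac12$, the corrections are $O(X^2+Y)$ and $O(\varepsilon^2)$ respectively. The two reduced matrices thus agree up to $o(\varepsilon)$, uniformly in $\theta$. The weight $e^{2\chi}$ in the norm adds only $O(Y)$. This proves part (a).

Suppose also that the $n$-th eigenvalue of $\mathcal M_\varepsilon$ is separated from the others by $c\varepsilon$ for all $\theta$. Then the $n$-th eigenprojections of $H(\theta)$ and $\mathcal M_\varepsilon(\theta)$ differ by $o(1)$ in norm, so their Chern numbers agree.

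*Step 2: the gaps.* The $k$ with $|k+\theta|^2=\lambda_n(\theta)$ are the lattice points on a circle. If there are $m\ge3$ of them, call $\theta$ a *vertex of level $n$*, and call the nonzero vectors $\pm(k-k')$ its *chords*. Each level has finitely many vertices modulo $\mathbb Z^2$. A circle with $j$ interior points serves the levels $j+1,\dots,j+m$.

At a vertex $\vartheta$ form the $m\times m$ matrices
$$\mathcal M_\vartheta(x)={\rm diag}(2k\cdot x)+W(\vartheta),\qquad x\in\mathbb R^2,$$
indexed by the points of the circle. We claim that almost surely

1. $W_{kk'}(\theta)\ne0$ for all $\theta$ and $k\ne k'$;
2. $\mathcal M_\vartheta(x)$ has simple spectrum for every vertex $\vartheta$ and every $x$.

Property 1 holds because $\zeta_q/\zeta_q'$ is not purely imaginary.

For property 2, note that a chord occurs at most twice on a circle. When it occurs twice, the two values of $t$ are opposite and nonzero. So the entries of $W(\vartheta)$ above the diagonal have a joint density.

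Hermitian matrices with an eigenvalue of multiplicity $\mu\ge2$ form, locally, a manifold of codimension $\mu^2-1\ge3$. Its normal vectors are matrices with range in the eigenspace. A nonzero diagonal normal vector would make a coordinate vector an eigenvector, which is impossible when all off-diagonal entries are nonzero. Varying those entries is therefore transversal to the manifold. So the degenerate pairs $(x,W)$ have codimension at least three, and their projection along the two-dimensional $x$ is a null set. This proves the claim.

Now take any sequences $\varepsilon_i\to0$ and $\theta_i\to\theta$. Along a subsequence, each number $(|k+\theta_i|^2-\lambda_n(\theta_i))/\varepsilon_i$ has a finite or infinite limit. By degenerate perturbation theory, the $n$-th level is governed by the matrix formed from the finite limits and the corresponding block of $W(\theta)$.

If this matrix has size one or two, its spectrum is simple by property 1. If it has size at least three, then $\theta$ is a vertex. Since three concyclic points are not collinear, $(\theta_i-\theta)/\varepsilon_i$ then converges to some $x$. The matrix is $\mathcal M_\theta(x)$ up to a constant, and property 2 applies.

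By compactness, the gaps around the $n$-th level are at least $c(Z)\varepsilon$ for small $\varepsilon$. So with probability tending to one, $C_n$ equals the $n$-th Chern number $F(Z)$ of $\mathcal M_\varepsilon$.

*Step 3: a cubic polynomial.* Fix $n$. Call a vertex with $m=3$ a *triangle*. Call a chord *clean* if it belongs to no vertex of level $n$ with $m\ge4$. For a clean chord $q$, replace $Z_q$ by $e^{i\alpha}Z_q$ and let $\alpha$ run from $0$ to $\pi$. Property 1 persists, and property 2 can fail only at triangles with side $q$.

At such a triangle put $\Pi_\vartheta=W_{12}W_{23}W_{31}$, labelled so that $k_1-k_2=q$. A double eigenvalue $\lambda$ means $\mathcal M_\vartheta(x)=\lambda\pm bb^*$. This happens exactly when $\Pi_\vartheta$ is real, and then for a unique $x$, because the off-diagonal moduli determine the $|b_i|$. The two lower levels touch if $\Pi_\vartheta>0$, and the two upper levels if $\Pi_\vartheta<0$.

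The crossing is conical. To see this, make $b$ real by a diagonal unitary; its entries are nonzero. A real diagonal matrix whose compression to $b^\perp$ vanishes has the form $bd^T+db^T$. Then $d_i/b_i+d_j/b_j=0$ for all three pairs, so $d=0$. Thus varying $x$ spans the real symmetric matrices on $b^\perp$, modulo scalars. The derivative in $\alpha$ compresses to a nonzero imaginary antisymmetric matrix, because $b_3\neq0$.

A small sphere around the crossing in $(x,\alpha)$ therefore carries Chern number $\pm1$ for each of the two levels [18]. By continuity, the sign does not depend on $Z$.

Repeat the compactness argument of Step 2 with the extra parameter $\alpha$. For small $\varepsilon$, the $n$-th level of $\mathcal M_\varepsilon$ is simple outside these spheres, where $\theta=\vartheta+\varepsilon x$. On the spheres its eigenprojection converges to that of $\mathcal M_\vartheta$. By Stokes' theorem the change of $F$ is the sum of the enclosed charges.

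During the rotation, $e^{i\alpha}\Pi_\vartheta$ crosses the positive axis if ${\rm Im}\,\Pi_\vartheta<0$, and the negative axis otherwise. Hence
$$F(Z)\big|_{Z_q\to-Z_q}-F(Z)={\rm const}+\tfrac12\sum_{\vartheta\ni q}\gamma_{\vartheta,q}\,{\rm sgn\,Im}\,\Pi_\vartheta .\tag{12}$$
The coefficients are deterministic, and $\gamma_{\vartheta,q}=\pm1$ whenever $n$ is the lowest of the three levels of $\vartheta$.

Multiply each clean $Z_q$ by an independent random sign $s_q$. This preserves the law of $Z$, and multiplies $\Pi_\vartheta$ by the signs of its clean sides. Expand $F$ in monomials of the $s_q$. The left side of (12) is $-2$ times the part containing $s_q$. So $F$ is a polynomial of degree at most three in the signs.

Three sides determine a triangle up to translation and inversion. They therefore belong to exactly two vertices $\pm\vartheta$ with $m=3$. These two are distinct, since a circle centred in $\frac12\mathbb Z^2$ has even $m$. If all three sides are clean and $n$ is the lowest level, the coefficient of their cubic monomial is
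$$-\tfrac14\big(\gamma_{\vartheta,q}\,{\rm sgn\,Im}\,\Pi_\vartheta+\gamma_{-\vartheta,q}\,{\rm sgn\,Im}\,\Pi_{-\vartheta}\big)\in\{0,\pm\tfrac12\}.\tag{13}$$

Without a field, time reversal makes the two terms cancel. With it, the side $q$ contributes $\zeta_q-it\zeta_q'$ at $\vartheta$ and $\zeta_q+it\zeta_q'$ at $-\vartheta$. If $1\le|t|\le6$, this pair is a uniformly nondegenerate Gaussian vector in $\mathbb C^2$. Given the other two sides, all four combinations of signs in (13) then have probability at least $c$. So (13) is nonzero with probability at least $c$.

*Step 4: counting triangles.* We use three published results.

- **(F4)** A disc of radius $R\ge1$, with any centre, contains $\pi R^2+O(R^{2/3})$ lattice points [19].
- **(F5)** Up to translation, there are $O(R^3)$ sets of four lattice points lying on a circle of radius at most $R$ [20].
- **(F6)** Let a multilinear cubic polynomial in independent random signs have $\nu$ cubic monomials on disjoint sets of variables, with coefficients at least one in modulus. Then it falls in any given interval of length one with probability at most $\nu^{-1/2+o(1)}$ [21].

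Consider the levels $N_1\le n<2N_1$ for a large $N_1$, and put $R=\sqrt{N_1/\pi}$. Their circles have radii between $R-1$ and $\sqrt2R+1$.

Take $q$ with $R/2\le|q|\le R$. Move the centre of a circle through $0$ and $q$ outwards from the midpoint of this chord. At some circle the number of interior lattice points passes from less than $n$ to at least $n$. There $j\le n-1$ and $n\le j+m-2$, so it is a vertex of level $n$.

If $q$ is clean, then $m=3$ and $j=n-1$, so $n$ is the lowest level. Moreover $|t|=2d/|q|\in[1,6]$, where $d$ is the distance from the centre to the chord. There are at least $cR^2$ choices of $q$. We discard some of them, with the following losses on average over $n$.

- *Chords that are not clean.* A circle with $m\ge4$ serves $m$ levels and has fewer than $m^2$ chords. Since $m^3\le64\binom m4$, (F5) gives $O(R)$ such chords per level.
- *Triangles with a side at distance $d<R^{5/6}$ from the centre.* The side can be chosen in $O(R^2)$ ways. The third point then lies within $O(R^{5/6})$ of a fixed circle, which leaves $O(R^{11/6})$ choices. This gives $O(R^{11/6})$ triangles per level.
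- *Remaining triangles with a side that is not clean.* Given $n$ and a side with $d\ge R^{5/6}$, (F4) fixes $d^2$ up to $O(R^{2/3})$, and hence $d$ up to $O(R^{-1/6})$. The third point lies in one of two annuli of that width. By (F4) again, a chord is a side of only $O(R^{5/6})$ remaining triangles. The loss is $O(R^{11/6})$ per level.

By Markov's inequality, at least $cR^2$ triangles survive for all but a fraction $O(R^{-1/6})=O(N_1^{-1/12})$ of the levels. For each such level, a greedy choice gives $cR^{7/6}$ triangles with pairwise disjoint sets of sides. Their coefficients (13) are independent. Except with exponentially small probability, $\nu\ge cN_1^{7/12}$ of them are nonzero.

Apply (F6) to $2F$, conditionally on $Z$. For these levels,
$$\limsup_{h\to0}\mathbb P(|C_n|\le n^{1/5})\le CN_1^{1/5-7/24+o(1)}\le CN_1^{-1/12}.$$
Adding the exceptional levels and summing over dyadic $N_1\le N$ proves part (b). ∎

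Equation (2) shows how the critical energy depends on the disorder. The field lowers $E_c$ and the potential raises it, and the two logarithms cancel at $w=\pi h$. For $w<\pi h$ the localized region of Theorem 1 extends into the clean band. A decrease of $E_c$ with the field was also seen in Ref. [3], although the values $h=0.4$ to $0.6$ used there are too large for a quantitative comparison.

In conclusion, at weak disorder the critical energy of Ref. [3] is given by (2). All states beyond it are localized, and just inside it almost every state of a sample of size (3) has a large Chern number. We have not decided whether extended states exist in the infinite system at fixed disorder. Theorem 2 covers only energies within $O(h)$ of $\pm E_c$, and samples in which the disorder is still perturbative apart from the shift (2). It shows that a fraction of Hall-carrying states close to one already arises in that regime, so such a fraction in small samples does not by itself establish a metal.

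---

[1] E. Abrahams, P. W. Anderson, D. C. Licciardello and T. V. Ramakrishnan, Phys. Rev. Lett. **42**, 673 (1979).

[2] OpenAI, *Pure-Point Spectrum for the Two-Dimensional Anderson Model at Every Positive Disorder*, preprint (2026), github.com/openai/math.

[3] D. N. Sheng and Z. Y. Weng, Phys. Rev. Lett. **75**, 2388 (1995); cond-mat/9503035.

[4] A. G. Aronov, A. D. Mirlin and P. Wölfle, Phys. Rev. B **49**, 16609 (1994).

[5] K. Yang and R. N. Bhatt, Phys. Rev. B **55**, R1922 (1997); A. Furusaki, Phys. Rev. Lett. **82**, 604 (1999).

[6] F. Klopp, S. Nakamura, F. Nakano and Y. Nomura, Ann. Henri Poincaré **4**, 795 (2003).

[7] L. Erdős and D. Hasler, J. Stat. Phys. **146**, 900 (2012).

[8] M. Aizenman, Rev. Math. Phys. **6**, 1163 (1994).

[9] A. Elgart, Duke Math. J. **146**, 331 (2009).

[10] D. J. Thouless, M. Kohmoto, M. P. Nightingale and M. den Nijs, Phys. Rev. Lett. **49**, 405 (1982); D. P. Arovas et al., Phys. Rev. Lett. **60**, 619 (1988); Y. Huo and R. N. Bhatt, Phys. Rev. Lett. **68**, 1375 (1992).

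[11] P. N. Walker and M. Wilkinson, Phys. Rev. Lett. **74**, 4055 (1995).

[12] R. Allez and K. Chouk, arXiv:1511.02718; L. Morin and A. Mouzard, Stochastic Process. Appl. **143**, 160 (2022).

[13] M. Hairer and C. Labbé, Electron. Commun. Probab. **20**, no. 43 (2015).

[14] M. Aizenman and S. Molchanov, Commun. Math. Phys. **157**, 245 (1993); M. Aizenman, J. H. Schenker, R. M. Friedrich and D. Hundertmark, Commun. Math. Phys. **224**, 219 (2001).

[15] F. Wegner, Z. Phys. B **44**, 9 (1981); N. Minami, Commun. Math. Phys. **177**, 709 (1996); for complex hopping, G. M. Graf and A. Vaghi, Lett. Math. Phys. **79**, 17 (2007).

[16] M. Aizenman and S. Warzel, *Random Operators* (AMS, Providence, 2015), Chap. 7.

[17] N. R. Cooper and R. Moessner, Phys. Rev. Lett. **109**, 215302 (2012).

[18] B. Simon, Phys. Rev. Lett. **51**, 2167 (1983).

[19] The bound is due to Sierpiński and van der Corput; see M. N. Huxley, *Area, Lattice Points, and Exponential Sums* (Oxford University Press, 1996).

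[20] M. N. Huxley and S. V. Konyagin, Acta Arith. **138**, 109 (2009).

[21] R. Meka, O. Nguyen and V. Vu, Theory Comput. **12**, no. 11 (2016).
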